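\documentclass[11pt]{article}
\usepackage{amssymb,amsthm,amsmath,mathrsfs,esint}
\usepackage[margin=28mm]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newtheorem{rmk}{Remark}[section]
\newtheorem{exa}{Example}[section]

\newcommand{\eps}{\varepsilon}
\DeclareMathOperator*{\essinf}{essinf}
\DeclareMathOperator{\tr}{tr}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\sF}{\mathscr{F}}
\newcommand{\sG}{\mathscr{G}}
\newcommand{\sP}{\mathscr{P}}
\newcommand{\ee}{\mathbf{e}}
\numberwithin{equation}{section}
\allowdisplaybreaks

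\begin{document}

\title{Sobolev Solutions of Stochastic Hamilton-Jacobi-Bellman Equations with Controlled Diffusion}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We solve in Sobolev spaces the stochastic Hamilton-Jacobi-Bellman equation whose leading coefficients are random and depend on both the state and the control. In the super-parabolic case, with Lipschitz coefficients and H\"older costs, the value function has two square-integrable spatial derivatives and its martingale integrand has one, so the equation holds almost everywhere. In the degenerate case, with $C^{1,1}$ coefficients and semiconcave costs, the random measures attached to the controls have square-integrable densities whose pointwise infimum is zero. The solution is unique under a one-sided integrability condition on its Hessian. Examples show that uniqueness fails without this condition, and that existence can fail outside the two cases.
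\end{abstract}

\section{Introduction}

Fix $T>0$ and a complete probability space $(\Omega,\sF,\bP)$ carrying two independent Wiener processes $W$ and $\bar W$, of dimensions $m$ and $\bar m\ge0$. Write $\{\sF_t\}$ and $\{\sG_t\}$ for the augmented filtrations of $W$ and of $(W,\bar W)$, and $\sP$ for the predictable $\sigma$-algebra of $\{\sF_t\}$. We study the backward stochastic partial differential equation (BSPDE)
\begin{equation}\label{HJB}
\left\{\begin{aligned}
-du(t,x)&=\bH(u,\psi)(t,x)\,dt-\psi(t,x)\,dW_t, &&(t,x)\in[0,T)\times\bR^d;\\
u(T,x)&=G(x), &&x\in\bR^d,
\end{aligned}\right.
\end{equation}
where $\bH=\inf_{v\in U}\bH^v$ and
\[
\bH^v(u,\psi)=\tr\Big(\frac12\,aD^2u+\sigma D\psi\Big)+b'Du+f,\qquad a=\sigma\sigma'+\bar\sigma\bar\sigma'.
\]
The coefficients $b,\sigma,\bar\sigma,f$ depend on $(\omega,t,x,v)$. They are $\{\sF_t\}$-predictable, with no continuity in $(\omega,t)$.

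Peng \cite{Peng92} introduced this stochastic Hamilton-Jacobi-Bellman (HJB) equation to describe optimal control with random coefficients. He solved it in Sobolev spaces when it is super-parabolic and the diffusion is not controlled, and he posed the general case as an open problem (see \cite{Peng10}). For uncontrolled diffusion, the Sobolev theory was extended to jumps in \cite{MDST}, and Schauder solutions were recently obtained by Li, Tang and Ye \cite{LTY}. For controlled diffusion, Qiu \cite{Qiu18} introduced viscosity solutions, and in \cite{Qiu26} he proved their existence and uniqueness under hypotheses more general than ours. That notion does not assert that $D^2u$ and $D\psi$ are functions. In the smooth duality theorem of \cite{BDFF}, regularity of this kind is a hypothesis.

The closest work to ours is \cite{Qiu14}. Formally, $\mu^v=\bH^v(u,\psi)-\bH(u,\psi)$ satisfies
\begin{equation}\label{HJBv}
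-du+\mu^v\,dt=\bH^v(u,\psi)\,dt-\psi\,dW_t,\qquad \mu^v\ge0,\qquad \inf_v\mu^v=0 .
\end{equation}
For $b=0$ and $(\sigma,\bar\sigma)=v$, Theorem 4.1 of \cite{Qiu14} gives a unique weak solution based on \eqref{HJBv}. There $\psi$ takes values in $H^{-1}$, the $\mu^v$ are Radon measures, and their infimum vanishes in the sense that their integrals along suitably chosen trajectories are small. State-dependent coefficients were left open. For deterministic equations, formulations by measures go back to Krylov \cite{Kry80} and Lions \cite{Lions}.

Our main result, Theorem \ref{main}, allows random $b,\sigma,\bar\sigma$ depending on both $x$ and $v$. It shows that the $\mu^v$ are square-integrable functions, that their infimum vanishes almost everywhere, and that $\psi+(Du)'\sigma$ has a square-integrable gradient. This holds in each of two cases:
\begin{itemize}
\item the equation is super-parabolic, the coefficients are Lipschitz and the costs are H\"older;
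\item the equation is arbitrarily degenerate, the coefficients are $C^{1,1}$ and the costs are Lipschitz and semiconcave.
\end{itemize}
In the first case $D^2u$ and $D\psi$ are square-integrable, and \eqref{HJB} holds as written. To our knowledge this is the first general existence and uniqueness theorem for strong solutions of Peng's equation with controlled diffusion. Outside the two cases the conclusion can fail (Example \ref{ex1}), but the weak solution of \cite{Qiu14} is still a uniform limit of strong solutions (Corollary \ref{vanish}).

The proof has three ingredients.

The first is an energy estimate which controls $D\psi$ and $\mu^v$ by the \emph{positive part} of $D^2u$. It combines the sign of $\mu^v$ with the cancellation known for linear degenerate BSPDEs \cite{MaYong,DTZ}.

The second is a bound on this positive part for rough super-parabolic data, obtained by running three particles with one control until two of them collide. Hobson \cite{Hobson} used three particles in this way to propagate convexity in dimension one, and Ishii and Lions \cite{IL} tripled the variables to prove semiconcavity. Here the determinant formula of Karlin and McGregor \cite{KM} makes the errors summable over scales.

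The third is a stochastic form of Jensen's contact-set argument \cite{Jensen}, which gives uniqueness. It uses Krylov's shaking of the coefficients \cite{Kry00}, as does \cite{Qiu26}.

Section 2 contains the assumptions and two preliminary lemmas. Section 3 proves the a priori estimates for smooth data. Section 4 states and proves the main theorem and gives the examples, and Section 5 lists what remains open. The appendix contains the approximation by smooth Markovian problems, a device also used in \cite{Qiu18}.

\section{Preliminaries}

Matrices carry the Frobenius norm, $\psi$ is a row vector, and $D\psi$ is the $m\times d$ matrix $(\partial_i\psi^k)$. We write $[g]_\alpha$ for the $\alpha$-H\"older seminorm on $\bR^d$ and $\fint$ for an average. Put $\langle x\rangle=(1+|x|^2)^{1/2}$ and $\varpi(x)=e^{-\langle x\rangle}$. For $\tau\le T$, let $\cL^p_\tau$ be the space of predictable fields with
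\[
\|g\|_{p,\tau}^p:=E\int_0^\tau\!\!\int_{\bR^d}|g|^p\,\varpi\,dx\,dt<\infty .
\]
Fix an even smooth probability density $\rho$ supported in the unit ball, and set $\rho_r=r^{-d}\rho(\cdot/r)$ and $g^{(r)}=g*\rho_r$. For Lipschitz $\phi$ and $g\in L^2_{loc}$, the product $\phi\,\partial_ig$ means $\partial_i(\phi g)-g\,\partial_i\phi$. Thus $\bH^v(u,\psi)$ is a distribution whenever $Du,\psi\in\cL^2_\tau$.

The following assumption is in force throughout.

\medskip
$(\cA1)$ {\it $U$ is a separable metric space. The functions $b,\sigma,\bar\sigma,f$ are $\sP$-measurable in $(\omega,t)$ and continuous in $(x,v)$, and $G(x)$ is $\sF_T$-measurable. For some $L>0$ and $\alpha\in(0,1]$, the functions $b,\sigma,\bar\sigma$ are bounded by $L$ and $L$-Lipschitz in $x$, and $[f(t,\cdot,v)]_\alpha+[G]_\alpha\le L$. With $\bar f_t=\sup_v|f(t,0,v)|$,
\[
L_0:=E\Big[|G(0)|^2+\int_0^T\bar f_t^{\,2}\,dt\Big]<\infty .
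\]}

For existence we need \emph{one} of the next two assumptions.

\medskip
$(\cA2)$ {\it There is $\kappa>0$ such that $\bar\sigma\bar\sigma'\ge\kappa I$.}

\medskip
$(\cA3)$ {\it $\alpha=1$, the derivatives $Db,D\sigma,D\bar\sigma$ are $L$-Lipschitz in $x$, and $D^2f\le LI$, $D^2G\le LI$ in the sense of distributions.}

\medskip
Constants $C$ depend only on $d,T,L,L_0,\alpha,\kappa$ and on the parameters indicated. They do not depend on $U$, $m$ or $\bar m$.

\begin{rmk}
The costs in \cite{Qiu14} satisfy the bounds in $(\cA1)$, since a H\"older function is bounded in terms of its seminorm and its $L^2$ norm. Continuity in $v$, which is not assumed there, can be dropped if $U$ is a Borel subset of a Polish space and the coefficients are jointly measurable. Indeed, measurable selection \cite[Chapter III]{CV} gives predictable controls $\theta^1,\theta^2,\dots$ whose coefficients are, for a.e.\ $(\omega,t)$, locally uniformly dense among those of all $v\in U$. One then replaces $U$ by the set of indices.
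\end{rmk}

Let $\cU$ be the set of $U$-valued $\{\sG_t\}$-predictable processes. A \emph{trajectory} with control $\theta\in\cU$ is a solution of
\[
dX_s=b(s,X_s,\theta_s)\,ds+\sigma(s,X_s,\theta_s)\,dW_s+\bar\sigma(s,X_s,\theta_s)\,d\bar W_s .
\]
For the trajectory with $X_t=x$, define the cost and the value function by
\[
J(t,x;\theta)=E_{\sG_t}\Big[\int_t^Tf(s,X_s,\theta_s)\,ds+G(X_T)\Big],\qquad V(t,x)=\essinf_{\theta\in\cU}J(t,x;\theta).
\]

\begin{lem}\label{value}
{\rm(i)} We have $[J(t,\cdot;\theta)]_\alpha+[V(t,\cdot)]_\alpha\le C$ and
\[
|V(t,x)-E_{\sG_t}G(x)|\le C(T-t)^{\alpha/2}+E_{\sG_t}\int_t^T\big(\bar f_s+C\langle x\rangle\big)\,ds .
\]
{\rm(ii)} For $t\le t'\le T$, every trajectory starting at time $t$ from a bounded $\sG_t$-measurable point $\xi$ satisfies
\[
V(t,\xi)\le E_{\sG_t}\Big[\int_t^{t'}f(s,X_s,\theta_s)\,ds+V(t',X_{t'})\Big].
\]
For each $\eta>0$, some control makes the right-hand side at most $V(t,\xi)+\eta$.
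\end{lem}

\begin{proof}
Part (i) follows from the usual moment and stability estimates for trajectories. Controls can be pasted along countable $\sG_t$-measurable partitions. Hence for each $(t,x)$ and $\eta>0$ there is a control with $J(t,x;\theta)\le V(t,x)+\eta$ a.s. By (i), pasting over small cells in $\bR^d$ gives the same for random initial points. Concatenation of controls and the flow property now give (ii). This is the standard dynamic programming argument; compare \cite[Lemma 4.1]{Qiu14} and \cite[Section 3]{Qiu26}.
\end{proof}

For $g\in\cL^p_\tau$ with $1\le p<\infty$, and $r\le1/2$, set
\[
O_{r,p}g(t,x)=\Big(\int_{\bR^d}|g(t,x+ry)-g(t,x)|^pe^{-|y|}\,dy\Big)^{1/p}.
\]
Continuity of translations gives $O_{r,p}g\to0$ in $\cL^p_\tau$ as $r\to0$. Moreover, for every $z$,
\begin{equation}\label{osc}
\Big(\fint_{B_r(z)}|g(t,y)-g(t,x)|^p\,dy\Big)^{1/p}\le Ce^{|z-x|/r}\,O_{r,p}g(t,x).
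\end{equation}
We use this to write Friedrichs' commutator lemma in a form which is uniform in $v$.

\begin{lem}\label{comm}
Let $Du,\psi\in\cL^2_\tau$ and put $c_r=O_{r,2}Du+O_{r,2}\psi+r|Du|+r^\alpha$. Then $c_r\to0$ in $\cL^2_\tau$, and for a.e.\ $(\omega,t,x)$ and all $z$ and $v$,
\[
\big|\bH^v(u^{(r)},\psi^{(r)})-(\bH^v(u,\psi))^{(r)}\big|(t,z)\le Ce^{|z-x|/r}c_r(t,x).
\]
\end{lem}

\begin{proof}
For Lipschitz $\phi$ and any constant $c$, the value of $\phi\,\partial_ig^{(r)}-(\phi\,\partial_ig)^{(r)}$ at $z$ is
\[
\int\big[(\phi(z)-\phi(y))\,\partial_i\rho_r(z-y)+\partial_i\phi(y)\,\rho_r(z-y)\big](g(y)-c)\,dy .
\]
This is bounded by $C[\phi]_1\fint_{B_r(z)}|g-c|$. Apply it to the components of $Du$ and $\psi$, with $c=g(x)$, and use \eqref{osc}. The terms with $b$ and $f$ are bounded by $Cr\fint_{B_r(z)}|Du|$ and $Cr^\alpha$.
\end{proof}

\section{A priori estimates}

\subsection{Regular data}

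We call the data \emph{regular} if the following hold:
\begin{itemize}
\item $U$ is finite, and $\bar\sigma\bar\sigma'\ge\eps I$ for some $\eps>0$;
\item $b,\sigma,\bar\sigma,f$ are $C_b^\infty$ functions of $(t,x,Y_t)$, and $G$ is a $C_b^\infty$ function of $(x,Y_T)$, where $Y_t=\int_0^t\gamma\,dW$ and $\gamma$ is a smooth deterministic matrix with $\gamma\gamma'>0$ on $[0,T]$.
\end{itemize}
In this section the data are regular. The constants will not depend on $\eps$, on $\gamma$, or on the $C_b^\infty$ bounds.

The pair $(X,Y)$ is a uniformly nondegenerate controlled diffusion. By Theorem \ref{EK}, its Bellman equation has a classical solution $\mathbf u(t,x,y)$. Then $u(t,x)=\mathbf u(t,x,Y_t)$ and $\psi(t,x)=D_y\mathbf u(t,x,Y_t)'\gamma(t)$ solve \eqref{HJB} classically. Put
\[
F=\bH(u,\psi),\qquad \mu^v=\bH^v(u,\psi)-F\ge0,\qquad M=\max\{0,\lambda_{\max}(D^2u)\}.
\]
By It\^o's formula, along any trajectory
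\begin{equation}\label{ito}
d\,u(s,X_s)=\big(\mu^{\theta_s}(s,X_s)-f(s,X_s,\theta_s)\big)\,ds+\text{martingale}.
\end{equation}
The $\mu^v$ are bounded, uniformly continuous functions of $(t,x,Y_t)$, and $\min_v\mu^v=0$. Choose a minimizing $v$ at the start of each of many short time intervals. This gives controls for which $E_{\sG_t}\int_t^T|\mu^{\theta_s}(s,X_s)|^2ds$ is arbitrarily small. In particular $u=V$, so Lemma \ref{value} applies to $u$.

\begin{lem}\label{semiconcave}
Under $(\cA3)$, $|Du|+M\le C$ on $[0,T]\times\bR^d$.
\end{lem}

\begin{proof}
The gradient bound is Lemma \ref{value}(i). For the second bound we recall the classical argument. Let $X$ and $X^\pm$ start at time $t$ from $x$ and $x\pm z$, with one control. The Burkholder and Gronwall inequalities give
\[
E_{\sG_t}\sup_s\big(|X^\pm_s-X_s|^4+|X_s^++X_s^--2X_s|^2\big)\le C|z|^4 .
\]
For $\phi=f$ or $G$ we have $\phi(X^+)+\phi(X^-)-2\phi(X)\le C|X^+-X^-|^2+C|X^++X^--2X|$. So every $J(t,\cdot;\theta)$ is semiconcave with constant $C$, and so is their infimum.
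\end{proof}

\subsection{The energy estimate}

\begin{prop}\label{energy}
Suppose that $|Du|\le K$ on $[0,\tau]\times\bR^d$. Then for each $v\in U$, with the coefficients evaluated at $v$,
\[
\|\psi\|_{2,\tau}+\|\mu^v\|_{2,\tau}+\|D\psi+\sigma'D^2u\|_{2,\tau}+\|\bar\sigma'D^2u\|_{2,\tau}\le C_K\big(1+\|M\|_{2,\tau}\big).
\]
\end{prop}

\begin{proof}
Write $\|\cdot\|=\|\cdot\|_{2,\tau}$ and $\iint=E\int_0^\tau\!\int_{\bR^d}$, and let $C$ depend on $K$. Put
\[
\mu=\mu^v,\qquad q=D\psi+\sigma'D^2u,\qquad P=dM-\Delta u,\qquad \phi=\bar f_t+\langle x\rangle .
\]
Then $P=\tr(MI-D^2u)\ge0$ and $|D^2u|\le P+dM$. Integrating $\Delta u$ by parts, we get
\begin{equation}\label{L1}
\int|D^2u|\,\phi\varpi\,dx\le C\int(1+M)\,\phi\varpi\,dx ,
\end{equation}
and the same holds with $\phi$ replaced by $1$. The definition of $\bH$ gives $|F|+\mu\le C(P+M+|q|+\phi)$. Multiplying by $\mu$ and using Young's inequality,
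\begin{equation}\label{mu2}
\|\mu\|^2\le C\big(\cI+\|M\|^2+1\big),\qquad \cI:=\iint\big(|q|^2+|\bar\sigma'D^2u|^2+2P\mu\big)\varpi .
\end{equation}

It\^o's formula for $\int|Du|^2\varpi\,dx$, justified by mollification in $x$, gives
\begin{equation}\label{H1}
\iint\Big[2\big(\varpi\Delta u+D\varpi\cdot Du\big)F+\varpi|D\psi|^2\Big]\le C .
\end{equation}
For $g,h\in C^1_b$ and an exponentially decaying Lipschitz function $c$ with exponentially decaying gradient,
\[
\int c\,(\partial_lg\,\partial_ih-\partial_ig\,\partial_lh)=\int h\,(\partial_ig\,\partial_lc-\partial_lg\,\partial_ic).
\]
Use this with $h=\partial_lu$, first for $(g,c)=(\partial_ju,\varpi a^{ij})$ and then for $(g,c)=(\psi^k,\varpi\sigma^{ik})$, and sum over the indices. We find
\[
\int\Big[\Delta u\,\tr\big(aD^2u+2\sigma D\psi\big)+|D\psi|^2\Big]\varpi
\ge\int\Big[|q|^2+|\bar\sigma'D^2u|^2-C\big(|D^2u|+|q|\big)\Big]\varpi .
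\]
Now insert $F=\bH^v(u,\psi)-\mu$ in the term $\Delta u\,F$ of \eqref{H1}, and note that $-\mu\Delta u=P\mu-dM\mu$. All remaining terms are at most linear in $D^2u$ and $q$. Hence, by \eqref{L1},
\[
\cI\le C+C\iint\big(\phi|D^2u|+|q|+M\mu\big)\varpi\le C\big(1+\|M\|+\|q\|+\|M\|\,\|\mu\|\big).
\]
Together with \eqref{mu2}, this yields $\cI+\|\mu\|^2\le C(1+\|M\|^2)$.

Finally, Lemma \ref{value}(i) gives $\sup_tE\int u^2\varpi\,dx\le C$. It\^o's formula for $\int u^2\varpi\,dx$ and one integration by parts give
\[
\|\psi\|^2\le C+2\iint u\big(\bH^v(u,\psi)-\mu\big)\varpi\le C\big(1+\|\psi\|+\|\mu\|\big).\qedhere
\]
\end{proof}

\subsection{One-sided Hessian bound in the super-parabolic case}

In this subsection we assume $(\cA2)$. For $\ell>0$ and $s\ge0$, define
\[
\Theta_{\ell,s}(t,x)=\Big(E_{\sF_t}\sup_{|z-x|\le\sqrt\ell}|Du(t+s,z)-Du(t,x)|^2\Big)^{1/2}.
\]

\begin{lem}\label{three}
Let $0\le t<t+h\le T$, and suppose that $|Du|\le K$ on $[t,t+h]\times\bR^d$. Put $\ell_k=2^{-k}\sqrt h$ and $r=\ell_N$, where $N\ge0$. For $0\le k\le N$ there is a measure $\pi_k$ on $[0,\ell_k^2]$, of mass at most $C$ and depending only on $(k,N,h,\kappa)$, such that for every $x$ and every unit vector $\ee$,
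\[
\frac{u(t,x+r\ee)+u(t,x-r\ee)-2u(t,x)}{r^2}\le Ch^{\alpha/2-1}+CK+C\sum_{k=0}^N\int\Theta_{\ell_k,s}(t,x)\,\pi_k(ds).
\]
\end{lem}

\begin{proof}
All expectations in this proof are conditional on $\sF_t$.

\emph{Step 1: non-collision.} Let $\beta=(\beta^-,\beta^0,\beta^+)$ consist of independent real Brownian motions with variance $\kappa/2$ per unit time, started from $(-r,0,r)$ at time $t$. Let $\tilde W$ be a $d$-dimensional Wiener process, and take $\beta,\tilde W,W$ independent. Denote by $\zeta$ the first time at which two components of $\beta$ meet.

Divide $[t,t+h]$ into the blocks $I_N=[t,t+\ell_N^2]$ and $I_k=[t+\ell_{k+1}^2,t+\ell_k^2]$ for $k<N$. Let $s_k$ be the left end of $I_k$, and set
\[
A_k=\{\zeta>s_k\},\qquad \zeta_k=\zeta\wedge(t+\ell_k^2),\qquad \Lambda_k=\ell_k+\sup_{s\in I_k}|\beta_s| .
\]
We claim that
\begin{equation}\label{KMest}
E\big[1_{A_k}\Lambda_k^j\big]\le Cr^3\ell_k^{j-3},\qquad 0\le j\le3 .
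\end{equation}
For $k=N$ this is clear. By the Karlin--McGregor formula \cite{KM}, the density of $\beta_{t+s}$ on $\{\zeta>t+s\}$ is $\det[p_s(y_j-ir)]_{i,j\in\{-1,0,1\}}$ for ordered $y$, where $p_s$ is the Gaussian transition density. Row operations replace the three rows by the zeroth, first and second differences of $p_s$ with step $r$. For $s\ge r^2$ the density is therefore at most
\[
C(r/\sqrt s)^3\,s^{-3/2}e^{-|y|^2/(Cs)} .
\]
Taking $s=\ell_{k+1}^2$ and using the Markov property gives \eqref{KMest}.

\emph{Step 2: three collinear particles.} Put $\hat W=(W,\tilde W)$ and $\Sigma=\big(\sigma,(\bar\sigma\bar\sigma'-\frac\kappa2\ee\ee')^{1/2}\big)$. By $(\cA2)$, $\Sigma$ is bounded and Lipschitz in $x$ with constant $C$, and $\Sigma\Sigma'+\frac\kappa2\ee\ee'=a$. So \eqref{ito} also holds for the solution of
\begin{equation}\label{mid}
dX_s=b(s,X_s,\theta_s)\,ds+\Sigma(s,X_s,\theta_s)\,d\hat W_s+\ee\,d\beta^0_s,\qquad X_t=x .
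\end{equation}
Given $\eta>0$, choose $\theta$ adapted to $(\hat W,\beta^0)$ with $E\int_t^T|\mu^{\theta_s}(s,X_s)|^2ds\le\eta^2$. Define
\begin{gather*}
X^\pm=X+(\beta^\pm-\beta^0)\ee,\qquad \lambda^+=\beta^0-\beta^-,\qquad \lambda^-=\beta^+-\beta^0,\\
S_s=\sum_\pm\lambda^\pm_s\big(u(s,X^\pm_s)-u(s,X_s)\big).
\end{gather*}
Then $\lambda^\pm\ge0$ up to time $\zeta$, and $S_\zeta=0$. Also, $S_t$ is $r^3$ times the quotient to be estimated. By Lemma \ref{value}(i) and \eqref{KMest},
\begin{equation}\label{end}
E|S_{\zeta\wedge(t+h)}|\le CE\big[1_{A_0}\Lambda_0^{1+\alpha}\big]\le Cr^3h^{\alpha/2-1}.
\end{equation}

\emph{Step 3: one block.} Fix $k$, write $\ell=\ell_k$ and $\Lambda=\Lambda_k$, and work on $A_k$. Let $\tilde X^\pm$ start from $X^\pm_{s_k}$ at time $s_k$ and solve the equation in \eqref{mid}, with the same control $\theta$ but with $\beta^\pm$ in place of $\beta^0$. Define $\tilde S$ like $S$, with $\tilde X^\pm$ in place of $X^\pm$. The difference $\Xi^\pm=\tilde X^\pm-X^\pm$ satisfies
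\[
d\Xi^\pm=\big(b(\tilde X^\pm)-b(X)\big)\,ds+\big(\Sigma(\tilde X^\pm)-\Sigma(X)\big)\,d\hat W,\qquad |\tilde X^\pm-X|\le|\Xi^\pm|+2\Lambda .
\]
Let $E^\beta$ denote expectation given the whole path of $\beta$. Under this conditioning $\hat W$ remains a Wiener process and $\zeta_k$ is constant. Gronwall's inequality therefore gives
\begin{equation}\label{Xi}
E^\beta\sup_{I_k}|\Xi^\pm|^2\le C\ell^2\Lambda^2,\qquad \big|E^\beta\,\Xi^\pm_{\zeta_k}\big|\le C\ell^2\Lambda .
\end{equation}

The martingale part of $u(s,\tilde X^\pm_s)$ is an integral against $(\hat W,\beta^\pm)$, while $\lambda^\pm$ involves only the other two components of $\beta$. Likewise, $u(s,X_s)$ is driven by $(\hat W,\beta^0)$, while its weight is $\lambda^++\lambda^-=\beta^+-\beta^-$. So no covariation appears when the product rule is applied to $\tilde S$. By \eqref{ito} and $\mu^v\ge0$, the drift of $\tilde S$ before $\zeta$ is at least
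\[
-(\lambda^++\lambda^-)\,\mu^{\theta_s}(s,X_s)-L\sum_\pm\lambda^\pm|\tilde X^\pm-X|^\alpha .
\]
Consequently,
\begin{equation}\label{drift}
E\big[1_{A_k}(S_{s_k}-\tilde S_{\zeta_k})\big]\le CE\big[1_{A_k}\ell^2\Lambda^{1+\alpha}\big]+C\eta .
\end{equation}

It remains to compare $\tilde S$ and $S$ at time $\zeta_k$. At that time,
\[
u(\zeta_k,\tilde X^\pm)-u(\zeta_k,X^\pm)=Du(t,x)\cdot\Xi^\pm+R^\pm,\qquad |R^\pm|\le|\Xi^\pm|\sup_z|Du(\zeta_k,z)-Du(t,x)|,
\]
where $z$ runs over the segment joining $X^\pm$ to $\tilde X^\pm$. By Chebyshev's inequality, this segment leaves $B_{\sqrt\ell}(x)$ with conditional probability at most $C\Lambda^2/\ell$. Since $u$ is independent of $\beta$, the Cauchy--Schwarz inequality and \eqref{Xi} give
\[
E^\beta|R^\pm|\le C\ell\Lambda\big(\Theta_{\ell,\zeta_k-t}(t,x)+K\Lambda\ell^{-1/2}\big).
\]
Using \eqref{Xi} once more for the linear term, we obtain
\begin{equation}\label{reset}
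E^\beta\big[\tilde S_{\zeta_k}-S_{\zeta_k}\big]\le C\big(K\ell^2\Lambda^2+K\ell^{1/2}\Lambda^3+\ell\Lambda^2\,\Theta_{\ell,\zeta_k-t}(t,x)\big).
\end{equation}

\emph{Step 4: summation.} Put $\pi_k(\cdot)=r^{-3}\ell_k\,E[1_{A_k}\Lambda_k^2\,;\ \zeta_k-t\in\cdot\,]$. By \eqref{KMest} its mass is at most $C$. From \eqref{KMest}, \eqref{drift} and \eqref{reset},
\[
E\big[1_{A_k}(S_{s_k}-S_{\zeta_k})\big]\le Cr^3\Big(\ell_k^\alpha+K\ell_k^{1/2}+\int\Theta_{\ell_k,s}(t,x)\,\pi_k(ds)\Big)+C\eta .
\]
The left-hand sides sum to $S_t-ES_{\zeta\wedge(t+h)}$. Use \eqref{end} and let $\eta\to0$.
\end{proof}

\begin{prop}\label{hessian}
Under $(\cA2)$, we have $|Du(t,x)|\le C(T-t)^{(\alpha-1)/2}$, and $\|M\|_{p,\tau}\le C_{p,\tau}$ for all $p<\infty$ and $\tau<T$.
\end{prop}

\begin{proof}
\emph{The gradient.} Let $K^*$ be the essential supremum of $(T-t)^{(1-\alpha)/2}|Du(t,x)|$, which is finite. Apply Lemma \ref{three} with $h=(T-t)/2$ and $K=h^{(\alpha-1)/2}K^*$, using only $\Theta\le2K$. The quotients $Q_N=(u(t,x+\ell_N\ee)-u(t,x))/\ell_N$ then satisfy
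\[
Q_{N-1}-Q_N\le C\ell_N\big(h^{\alpha/2-1}+(N+1)K\big),\qquad |Q_N|\le C\ell_N^{\alpha-1}.
\]
Sum over $N>j$ to bound $-\ee\cdot Du(t,x)$ from above. As $\ee$ is arbitrary, $K^*\le C_j+C(j+1)2^{-j}K^*$. A large $j$ gives $K^*\le C$.

\emph{The Hessian.} We may assume $p>\max(d,2)$. Fix $\tau_1<T$, and let constants depend on $p$ and $\tau_1$. Thus $|Du|\le C$ on $[0,\tau_1]$. Put $\Phi(\tau)=\|M\|_{p,\tau}$, which is bounded in $\tau$ because the data are regular. Take $\tau<\tau'\le\tau_1$ and $h=\tau'-\tau$. In Lemma \ref{three}, maximize over $\ee$ and let $N\to\infty$. Fatou's lemma and Minkowski's inequality give
\begin{equation}\label{sum}
\Phi(\tau)\le Ch^{-1}+C\sum_{k\ge0}\ \sup_{s\le\ell_k^2}\|\Theta_{\ell_k,s}\|_{p,\tau}.
\end{equation}
We claim that
\begin{equation}\label{theta}
\|\Theta_{\ell,s}\|_{2,\tau}\le C\sqrt\ell\,\big(1+\Phi(\tau')\big),\qquad s\le\ell^2\le h .
\end{equation}
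By Proposition \ref{energy} and $(\cA2)$, the $\cL^2_{\tau'}$ norms of $D^2u$, $\psi$, $D\psi$ and $F$ are at most $C(1+\Phi(\tau'))$. Put $R=\sqrt\ell$. We split $Du(t+s,z)-Du(t,x)$ into three differences.

First, work at time $t+s$ and put $c=Du^{(R)}(x)$. For $z\in B_R(x)$, a unit vector $\ee$ and $0<y\le R$, we have $\ee\cdot(Du(z+y\ee)-Du(z))\le\int_0^RM(z+y'\ee)\,dy'$. If also $\ee\cdot(Du(z)-c)\le-\frac12|Du(z)-c|$, it follows that
\[
\tfrac12|Du(z)-c|\le|Du(z+y\ee)-c|+\int_0^RM(z+y'\ee)\,dy' .
\]
Average over the cone of such points $z+y\ee$. Poincar\'e's inequality, and H\"older's inequality with $p>d$, give
\[
\sup_{z\in B_R(x)}|Du(z)-c|\le CR\fint_{B_{2R}(x)}|D^2u|+CR\Big(\fint_{B_{2R}(x)}M^p\Big)^{1/p}.
\]
Second, the mollified equation and $s\le R^4$ give
\[
\|Du^{(R)}(\cdot+s)-Du^{(R)}\|_{2,\tau}\le CR^{-1}\big(s\|F\|_{2,\tau'}+\sqrt s\,\|\psi\|_{2,\tau'}\big)\le CR\big(1+\Phi(\tau')\big).
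\]
Third, $\|Du^{(R)}-Du\|_{2,\tau}\le CR\|D^2u\|_{2,\tau}$. These three bounds prove \eqref{theta}.

Since $\Theta$ is bounded, $\|\Theta\|_{p,\tau}\le C\|\Theta\|_{2,\tau}^{2/p}$. So the series in \eqref{sum} converges geometrically, and
\[
\Phi(\tau)\le Ch^{-1}+C\big(1+\Phi(\tau')\big)^{2/p}\le\frac{C}{\tau'-\tau}+\frac12\Phi(\tau').
\]
Iterating along the times $\tau_1-(2/3)^j(\tau_1-\tau)$, $j\ge0$, gives $\Phi(\tau)\le C/(\tau_1-\tau)$.
\end{proof}

\section{Solvability of the stochastic HJB equation}

\subsection{Definition and main result}

We return to general data.

\begin{defn}\label{def}
A pair $(u,\psi)$ of $\{\sF_t\}$-predictable fields is a \emph{Sobolev solution} of \eqref{HJB} if the following hold.
\begin{itemize}
\item[(a)] $u$ is a.s.\ continuous on $[0,T]\times\bR^d$, $u(T)=G$, $E\sup_t|u(t,0)|^2<\infty$, and $\sup_t[u(t)]_\alpha$ is essentially bounded.
\item[(b)] For each $\tau<T$ we have $Du,\psi\in\cL^2_\tau$, and for each $v\in U$ there is a nonnegative $\mu^v\in\cL^2_\tau$ such that
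\begin{equation}\label{weak}
-du+\mu^v\,dt=\bH^v(u,\psi)\,dt-\psi\,dW_t
\end{equation}
on $[0,\tau]$, after testing against any function in $C_c^\infty(\bR^d)$.
\item[(c)] $\essinf_{v\in U}\mu^v=0$, $\ \bP\otimes dt\otimes dx$-a.e.
\item[(d)] For each $\tau<T$ there is a nonnegative $M\in\cL^{2d}_\tau$ such that $D^2u\le MI$ in the sense of distributions, for a.e.\ $(\omega,t)$.
\end{itemize}
\end{defn}

The field $\psi$ is determined by $u$, through the martingale part of \eqref{weak}. If $D^2u,D\psi\in\cL^2_\tau$, then (b) and (c) say exactly that the drift of $-u$ equals $\bH(u,\psi)$ almost everywhere.

\begin{thm}\label{main}
Let $(\cA1)$ hold.
\begin{itemize}
\item[\rm(i)] BSPDE \eqref{HJB} has at most one Sobolev solution $(u,\psi)$, and for this solution $u=V$.
\item[\rm(ii)] If $(\cA2)$ or $(\cA3)$ holds, a Sobolev solution exists. For all $\tau<T$, $p<\infty$ and $v\in U$, the gradient $Du$ is bounded on $[0,\tau]$, one can take $M\in\cL^p_\tau$, and
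\[
D\psi+\sigma'D^2u\in\cL^2_\tau,\qquad \bar\sigma'D^2u\in\cL^2_\tau .
\]
Under $(\cA3)$ one can take $\tau=T$ and $M$ constant.
\item[\rm(iii)] Suppose that $(\cA2)$ holds, or that $(\cA3)$ holds and $\bar\sigma\bar\sigma'\ge\kappa I$ for a single $v\in U$. Then the solution is strong: for each $\tau<T$ we have $D^2u,D\psi\in\cL^2_\tau$, and for a.e.\ $x$, almost surely,
\[
u(t,x)=u(\tau,x)+\int_t^\tau\bH(u,\psi)(s,x)\,ds-\int_t^\tau\psi(s,x)\,dW_s,\qquad 0\le t\le\tau .
\]
\end{itemize}
\end{thm}

Both halves of the proof use the mollified equation. Let $(u,\psi)$ satisfy (a) and (b), and let $U_0\subset U$ be countable and dense. The distribution $F=\bH^v(u,\psi)-\mu^v$ does not depend on $v$. Put
\[
\cE_r=\bH(u^{(r)},\psi^{(r)})-F^{(r)} .
\]
By Lemma \ref{comm} and continuity in $v$,
\begin{equation}\label{Er}
\Big|\cE_r(t,z)-\inf_{v\in U_0}(\mu^v)^{(r)}(t,z)\Big|\le Ce^{|z-x|/r}c_r(t,x).
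\end{equation}
Each spatial derivative of $u^{(r)}$, $\psi^{(r)}$ and $F^{(r)}$ is bounded by $N_se^{|x|}$ for some $N\in L^2(\Omega\times[0,\tau])$ depending on $r$. Trajectories with bounded initial state have all exponential moments. So the It\^o--Wentzell formula \cite{Kry11} gives, for such trajectories and $t\le t'\le\tau$,
\begin{multline}\label{IW}
E_{\sG_t}\Big[u^{(r)}(t',X_{t'})+\int_t^{t'}f(s,X_s,\theta_s)\,ds\Big]-u^{(r)}(t,X_t)\\
=E_{\sG_t}\int_t^{t'}\big(\bH^{\theta_s}(u^{(r)},\psi^{(r)})-F^{(r)}\big)(s,X_s)\,ds\ \ge\ E_{\sG_t}\int_t^{t'}\cE_r(s,X_s)\,ds .
\end{multline}

\subsection{Existence}

\begin{proof}[Proof of Theorem \ref{main}(ii) and (iii)]
\emph{Step 1: properties (a), (b) and (d).} Take the regular data of Lemma \ref{approx}, with solutions $(u^n,\psi^n)$ and fields $\mu^{n,v}$, $M^n$. They are adapted to $(W,W^\circ)$, where $W^\circ$ is an auxiliary noise. The variable $V(t,x)$ is $\sG_t$-measurable and is the $L^2$ limit of $u^n(t,x)$. Hence it is also the limit of $E_{\sG_t}u^n(t,x)$, and is $\sF_t$-measurable. Put $u=V$.

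By Lemma \ref{semiconcave} or Proposition \ref{hessian}, $Du^n$ is uniformly bounded on $[0,\tau]$, and $M^n$ is bounded in every $\cL^p_\tau$. So the estimates of Proposition \ref{energy} are uniform in $n$. By these estimates and \eqref{L1}, for each ball $B$ the integral $\int_B(|D^2u^n|+|D\psi^n|)\,dx$ is bounded in $L^2(\Omega\times[0,\tau])$. Fix $v\in U_0$. In the equation \eqref{weak} for $u^n$, we may therefore replace the $n$-th coefficients by the true ones, with an error tending to zero in $L^1(\Omega\times[0,\tau]\times B)$. The same applies to the two expressions in (ii).

Now condition on $\sF_T$. This removes the integral against $W^\circ$, and it preserves the norm bounds and the inequalities $\mu^{n,v}\ge0$ and $D^2u^n\le M^nI$. Pass to weak limits along a diagonal subsequence. As \eqref{weak} is linear, we obtain (b), (d) and the assertions in (ii), for every $v\in U_0$. Any given $v$ can be included in $U_0$, and $\psi$ is determined by $u$, so they hold for all $v\in U$.

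By \eqref{weak}, each $u^{(r)}$ has a version continuous in $(t,x)\in[0,T)\times\bR^d$. Since $|u^{(r)}-u|\le Cr^\alpha$, so has $u$. The rest of (a) follows from Lemma \ref{value}(i) and Doob's inequality.

\emph{Step 2: property (c).} Put $\nu=\inf_{v\in U_0}\mu^v\in\cL^2_\tau$ and $\eps_r=c_r+O_{r,2}\nu$. Since $(\mu^v)^{(r)}\ge\nu^{(r)}$, inequalities \eqref{Er} and \eqref{osc} give
\begin{equation}\label{low}
\cE_r(s,z)\ge\nu(s,x)-Ce^{|z-x|/r}\eps_r(s,x).
\end{equation}
Fix $p>\max(d,2)$. Taylor's formula, the evenness of $\rho$ and $D^2u\le MI$ give, for a.e.\ $(\omega,s)$,
\begin{align}
(u^{(r)}-u)(s,z)&\le Cr^2\int_0^1\fint_{B_{yr}(z)}M\,dy\le Cr^2\Big(\fint_{B_r(z)}M^p\Big)^{1/p}\nonumber\\
&\le Cr^2\big(M(s,x)+e^{|z-x|/r}O_{r,p}M(s,x)\big).\label{up}
\end{align}
For nonsmooth $u$ this is obtained by a further mollification.

Fix $k\ge1$ and put $h=kr^2$. For each $(t,x)$ with $t+h\le\tau$, Lemma \ref{value}(ii) provides a trajectory from $(t,x)$ such that
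\[
E\Big[u(t+h,X_{t+h})+\int_t^{t+h}f(s,X_s,\theta_s)\,ds\Big]\le Eu(t,x)+rh .
\]
Subtracting this from \eqref{IW},
\[
E\int_t^{t+h}\cE_r(s,X_s)\,ds\le E(u^{(r)}-u)(t+h,X_{t+h})-E(u^{(r)}-u)(t,x)+rh .
\]
The coefficients are bounded, so $Ee^{2|X_s-x|/r}\le C_k$ for $t\le s\le t+h$. Insert \eqref{low} and \eqref{up}, and divide by $h$. For a.e.\ $(t,x)$ we get
\begin{align*}
\frac1hE\int_t^{t+h}\nu(s,x)\,ds\le{}&\frac Ck\,EM(t+h,x)-\frac1hE(u^{(r)}-u)(t,x)+r\\
&+C_k\Big(\frac1h\int_t^{t+h}\|\eps_r(s,x)\|_{L^2(\Omega)}\,ds+\|O_{r,p}M(t+h,x)\|_{L^2(\Omega)}\Big).
\end{align*}
The control no longer appears here. Integrate against $\varpi(x)\,dx\,dt$, and note that
\[
\Big|\int(u^{(r)}-u)\varpi\,dx\Big|=\Big|\int u\,(\varpi^{(r)}-\varpi)\,dx\Big|\le Cr^2\int|u|\varpi\,dx .
\]
Letting $r\to0$ gives $\|\nu\|_{1,\tau}\le C_{p,\tau}/k$. Since $k$ is arbitrary, $\nu=0$. This proves (ii).

Under the hypothesis of (iii), take a nondegenerate $v$. Then $D^2u=(\bar\sigma\bar\sigma')^{-1}\bar\sigma\,(\bar\sigma'D^2u)$ belongs to $\cL^2_\tau$, and hence so does $D\psi$. Thus (b) and (c) give $F=\bH(u,\psi)$ a.e., which proves (iii).
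\end{proof}

\subsection{Uniqueness}

\begin{proof}[Proof of Theorem \ref{main}(i)]
Let $(u,\psi)$ be a Sobolev solution. Constants may now depend on its H\"older bound. By (c) we can choose $U_0=\{v_1,v_2,\dots\}$ with $\inf_j\mu^{v_j}=0$ a.e. Taking $z=x$ in \eqref{Er},
\[
\limsup_{r\to0}\|\cE_r\|_{2,\tau}\le\Big\|\min_{j\le n}\mu^{v_j}\Big\|_{2,\tau}\qquad\text{for every }n .
\]
Hence
\begin{equation}\label{Ezero}
\cE_r\to0\quad\text{in }\cL^2_\tau .
\end{equation}

\emph{Step 1: $u\le V$.} Fix $t<T$, a control $\theta$ and a ball $B$. Let $X^x$ be the trajectory from $(t,x)$. We claim that for every continuous random function $g\ge0$ on $\bR^d$,
\begin{equation}\label{flow}
E\int_Bg(X^x_s)\,dx\le C_B\Big(E\int g^2\varpi\,dx\Big)^{1/2}.
\end{equation}
Suppose first that the coefficients are smooth in $x$. Then $x\mapsto X_s^x$ is a diffeomorphism \cite[Chapter 4]{Kunita}. Its Jacobian $j$ is the exponential of an It\^o process whose coefficients are bounded in terms of $L$ and $d$, so $Ej^{-2}\le C$. By Cauchy--Schwarz and a change of variables, the square of the left-hand side of \eqref{flow} is at most
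\[
E\int g^2\varpi\,dx\cdot E\int_B\frac{dx}{j\,\varpi(X_s^x)} ,
\]
and the second factor is at most $C_B$. Lipschitz coefficients are handled by mollification and Fatou's lemma.

Take $t'=\tau$ in \eqref{IW}, and integrate over $A\times B$ with $A\in\sG_t$. By \eqref{Ezero} and \eqref{flow}, the right-hand side tends to zero as $r\to0$. Then let $\tau\to T$, using (a). We get $E\int_B1_A\big(J(t,x;\theta)-u(t,x)\big)\,dx\ge0$. Since $A$, $B$ and $\theta$ are arbitrary, $u\le V$.

\emph{Step 2: a smooth comparison function.} For $\delta\in(0,1)$, let $V_\delta$ be the value function of the problem with controls $(v,z)\in U\times\bar B_\delta(0)$, coefficients $(b,\sigma,\bar\sigma,f)(t,x+z,v)$ and terminal cost $G$. Put $\underline V=V_\delta^{(\delta)}$. By stability of trajectories and Lemma \ref{value}(i),
\[
|\underline V-V|\le C\delta^\alpha,\qquad [\underline V(t)]_\alpha\le C,\qquad |D^2\underline V|\le C_\delta .
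\]
If $X$ is a trajectory of the original problem with control $\theta$, then $X-z$ is a trajectory of the new one with control $(\theta,z)$. Averaging Lemma \ref{value}(ii) over $z$ shows that $\underline V(s,X_s)+\int^sf$ is a submartingale.

For $\lambda\in(0,1)$ put $\lambda_s=\lambda e^{C_0(T-s)}$. We choose $C_0$ so large that $\lambda_s\langle X_s-y\rangle^2$ is a supermartingale for every trajectory and every $y$. Define
\[
w(s,y)=\min_{x\in\bR^d}\big[u^{(r)}(s,x)-\underline V(s,x)+\lambda_s\langle x-y\rangle^2\big].
\]
By the H\"older bounds, for $y$ in a ball $B$ all minimizers lie in a deterministic ball $B'$. This ball may depend on $B$ and $\lambda$, but not on $r$ or $\delta$.

\emph{Step 3: $u\ge V$.} Take a partition $t=t_0<\dots<t_n=\tau$ of mesh $\eta$. Let $\xi_k(y)$ be a minimizer at time $t_k$, chosen measurably in $(\omega,y)$ and $\sG_{t_k}$-measurable. On $(t_k,t_{k+1}]$ choose a control with
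\[
\bH^{\theta_s}(u^{(r)},\psi^{(r)})(s,\xi_k(y))\le\bH(u^{(r)},\psi^{(r)})(s,\xi_k(y))+\eta ,
\]
and let $X$ be its trajectory from $(t_k,\xi_k(y))$. Using $X_{t_{k+1}}$ as a competitor in the definition of $w(t_{k+1},y)$, we get from Step 2 and \eqref{IW} that
\[
Ew(t_{k+1},y)-Ew(t_k,y)\le E\int_{t_k}^{t_{k+1}}\big(\bH^{\theta_s}(u^{(r)},\psi^{(r)})-F^{(r)}\big)(s,X_s)\,ds .
\]
Replace $X_s$ by $\xi_k(y)$ in the integrand. By the bounds stated before \eqref{IW}, the total error over all $k$ is $O(\eta^{\alpha/2})$ for fixed $r$, uniformly in $y\in B$. Hence
\begin{equation}\label{disc}
Ew(\tau,y)-Ew(t,y)\le E\sum_k\int_{t_k}^{t_{k+1}}|\cE_r(s,\xi_k(y))|\,ds+O(\eta^{\alpha/2}).
\end{equation}

Put $\Psi_k(x)=x+D(u^{(r)}-\underline V)(t_k,x)/(2\lambda_{t_k})$, and let $M_r=\max\{0,\lambda_{\max}(D^2u^{(r)})\}$. The first and second order conditions at the minimum give $\Psi_k(\xi_k(y))=y$ and
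\[
0\le D\Psi_k(x)\le C_{\delta,\lambda}\big(1+M_r(t_k,x)\big)I\qquad\text{at }x=\xi_k(y).
\]
By the area formula,
\[
\int_B|\cE_r(s,\xi_k(y))|\,dy\le C_{\delta,\lambda}\int_{B'}|\cE_r(s,x)|\big(1+M_r(t_k,x)\big)^d\,dx .
\]
The field $M_r$ is bounded and continuous, and $M_r\le M^{(r)}$ a.e.\ by (d). Integrate \eqref{disc} over $B$ and let $\eta\to0$. We obtain
\[
\int_BE\big[w(\tau,y)-w(t,y)\big]\,dy\le C_{\delta,\lambda,B}\,\|\cE_r\|_{2,\tau}\big(1+\|M\|_{2d,\tau}^d\big),
\]
which tends to zero as $r\to0$ by \eqref{Ezero}. On the other hand,
\[
w(t,y)\le(u^{(r)}-\underline V)(t,y)+C\lambda,\qquad w(\tau,y)\ge-\sup_{B'}|u^{(r)}-\underline V|(\tau,\cdot).
\]
Therefore
\[
\fint_BE(u-V)(t,y)\,dy\ge-E\sup_{B'}|u-V|(\tau,\cdot)-C(\lambda+\delta^\alpha).
\]
The first term on the right tends to zero as $\tau\to T$, by (a) and Lemma \ref{value}(i). Then let $\lambda,\delta\to0$. Together with Step 1, this gives $u=V$.
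\end{proof}

\begin{cor}\label{vanish}
Assume only $(\cA1)$. For each $\eps\in(0,1)$, equation \eqref{HJB} with $\frac\eps2\Delta u$ added to its drift has a unique Sobolev solution $(u^\eps,\psi^\eps)$. This solution is strong, and $|u^\eps-V|\le C\eps^{\alpha/2}$.
\end{cor}

\begin{proof}
Enlarge $\bar W$ and replace $\bar\sigma$ by $(\bar\sigma,\sqrt\eps I)$. Then $(\cA2)$ holds and Theorem \ref{main} applies. The costs of each control change by at most $C\eps^{\alpha/2}$. Letting the controls observe the additional noise does not change $V$; see the end of the proof of Lemma \ref{approx}.
\end{proof}

\subsection{On the hypotheses}

\begin{exa}[Existence fails under $(\cA1)$ alone]\label{ex1}
Let $d=m=1$, $U=\{0,1\}$, $\sigma=v$, $b=\bar\sigma=f=0$ and $G(x)=|x|$. Jensen's inequality gives $V(t,x)=|x|$. By Theorem \ref{main}(i), a Sobolev solution would have $u=|x|$ and $\psi=0$. Then $\mu^1$ is the Dirac mass at $x=0$, which is not a function.
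\end{exa}

\begin{exa}[Uniqueness fails without (d)]\label{ex2}
We use the classical radial solutions of Gilbarg and Serrin \cite{GS}. Let $d\ge3$, $\alpha\in(\frac12,1)$ and $\Lambda=(d-1)/(1-\alpha)$. Let $U$ consist of the symmetric matrices $v$ with $I\le v^2\le\Lambda I$, and take $\bar\sigma=v$, $b=0$, $\sigma=0$. Choose $G$ with compact support, smooth away from the origin and equal to $|x|^\alpha$ near it. For small $x\ne0$,
\[
\inf_v\tr(v^2D^2G)=\alpha|x|^{\alpha-2}\big(d-1-\Lambda(1-\alpha)\big)=0 .
\]
So $f=-\frac12\inf_v\tr(v^2D^2G)$ is Lipschitz with compact support, and $(\cA1)$ and $(\cA2)$ hold. The pair $(G,0)$ satisfies (a)--(c). Moreover $D^2G\in L^p$ for all $p<d/(2-\alpha)$, which includes $p=2$. But $G\ne V(t,\cdot)$ for $t<T$, because $V(t,\cdot)$ is Lipschitz by Theorem \ref{main}(ii).

Thus the vanishing of $\inf_v\mu^v$ does not determine the solution, even among strong solutions. Taking $\alpha$ close to $1$ shows that the exponent $2d$ in (d) cannot be replaced by any $p<d$.
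\end{exa}

\begin{exa}[The exponent $2$ for $D\psi$ is optimal]
Let $d=m=1$, $\bar\sigma=1$, $b=\sigma=f=0$ and $G(x)=\sin x\,\sin\big(\int_0^Th\,dW\big)$. Here $h\in L^2(0,T)$ is deterministic and lies in no $L^p(0,T/2)$ with $p>2$. Both $(\cA2)$ and $(\cA3)$ hold. Direct computation gives
\[
\psi(t,x)=c(t)\,h(t)\,\sin x\,\cos\Big(\int_0^th\,dW\Big)
\]
with $c$ positive and continuous. Hence $D\psi\notin\cL^p_{T/2}$ for every $p>2$.
\end{exa}

\section{Comment}

Theorem \ref{main} leaves several questions open. If neither $(\cA2)$ nor $(\cA3)$ holds, the measures $\mu^v$ may be singular. We do not know whether their greatest lower bound, as measures, is then always zero. Example \ref{ex2} shows that this property alone would not characterize $V$; the characterizations available in that range are those of \cite{Qiu14,Qiu26} and Corollary \ref{vanish}. Under $(\cA2)$ our second-order estimates hold only on intervals $[0,\tau]$ with $\tau<T$, since $G$ is merely H\"older continuous. The best exponent in condition (d) lies between $d$ and $2d$ when $d\ge3$, and we have not determined it. Finally, we have not treated unbounded $b,\sigma,\bar\sigma$, or running costs depending on $u$ and $\psi+(Du)'\sigma$.

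\appendix
\section{Approximation by regular data}

We use the following form of the Evans--Krylov theorem.

\begin{thm}[{\cite[Section 6.4]{Kry87}}]\label{EK}
Let $\{A^v\}$ be a finite family of uniformly elliptic operators $A^v=a_v^{ij}\partial_{ij}+b_v^i\partial_i$ on $\bR^n$. Suppose that their coefficients and the functions $f^v$ belong to $C_b^\infty([0,T]\times\bR^n)$, and that $G\in C_b^\infty(\bR^n)$. Then the problem
\[
\partial_t\mathbf u+\min_v(A^v\mathbf u+f^v)=0,\qquad \mathbf u(T)=G
\]
has a solution for which $\mathbf u$, $\partial_t\mathbf u$, $D\mathbf u$ and $D^2\mathbf u$ are bounded and uniformly H\"older continuous on $[0,T]\times\bR^n$.
\end{thm}

Let $U_0=\{v_1,v_2,\dots\}$ be dense in $U$, and put $U_n=\{v_1,\dots,v_n\}$. Extend the probability space by a sequence $W^\circ$ of real Wiener processes and by a $d$-dimensional Wiener process $\bar W^\circ$, all independent of each other and of $\sG_T$. For a function $g$ of $x$, write $|g|_*=\sup_x|g(x)|/\langle x\rangle^2$.

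\begin{lem}\label{approx}
Assume $(\cA1)$ and one of $(\cA2)$, $(\cA3)$. There are regular data $(b^n,\sigma^n,\bar\sigma^n,f^n,G^n)$ with control set $U_n$, in which $W$ is enlarged by finitely many components of $W^\circ$ and $\bar W$ is enlarged by $\bar W^\circ$, with the following properties.
\begin{itemize}
\item[\rm(i)] They satisfy the same assumptions, with constants independent of $n$. The columns of $\sigma^n$ corresponding to $W^\circ$ are zero.
\item[\rm(ii)] Complete $\sigma$ and $\bar\sigma$ by zero columns, and set
\[
\delta_n(t)=\max_{v\in U_n}\big|(b^n-b,\ \sigma^n-\sigma,\ \bar\sigma^n-\bar\sigma,\ f^n-f)(t,\cdot,v)\big|_* .
\]
Then $Z_n:=\int_0^T\delta_n^2\,dt+|G^n-G|_*^2$ tends to zero in $L^1(\Omega)$.
\item[\rm(iii)] Their value functions satisfy $u^n(t,x)\to V(t,x)$ in $L^2(\Omega)$ for every $(t,x)$.
\end{itemize}
\end{lem}

\begin{proof}
Take smooth functions $\gamma_1,\gamma_2,\dots$ which are dense in $L^2(0,T;\bR^m)$, and put $Y^N_t=(\int_0^t\gamma_j'\,dW)_{j\le N}$. Up to null sets, the maps $(\omega,t)\mapsto(t,Y^N_t)$, $N\ge1$, generate $\sP$, and the variables $Y_T^N$ generate $\sF_T$.

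Fix $n$. The coefficients with $v\in U_n$ form a square-integrable predictable process $\Gamma$ with values in a separable Banach space, namely the continuous functions which are $o(|x|^2)$, with norm $|\cdot|_*$. So $\Gamma$ is approximated in $L^2$ by finite sums $\sum_i\chi_i(t,Y^N_t)\Gamma_i$. Here the $\Gamma_i$ are values taken by $\Gamma$, and $\{\chi_i\}$ is a $C_b^\infty$ partition of unity. We make three further changes.
\begin{itemize}
\item In each $\Gamma_i$, replace $f$ by $\varphi(f)$. Here $\varphi$ is bounded and smooth, equals the identity on a large interval, and satisfies $0\le\varphi'\le1$ and $|\varphi''|\le1$.
\item Mollify each $\Gamma_i$ in $x$.
\item Replace $Y^N$ by $Y^N+\eps(W^{\circ,1},\dots,W^{\circ,N})$, with $\eps>0$ small.
\end{itemize}
Each change can be made arbitrarily small in $L^2$. The bounds of $(\cA1)$ and $(\cA3)$ are preserved up to fixed changes of the constants. Treat $G$ in the same way, with the same $N$ and $\eps$.

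Let $S$ be the resulting approximation of $\bar\sigma$, and put $\bar\sigma^n=\big(S,(n^{-1}+\chi(S))I\big)$. Under $(\cA3)$ take $\chi=0$. Under $(\cA2)$ take a fixed smooth $\chi\ge0$ which vanishes where $SS'\ge\kappa I$ and equals $\sqrt\kappa$ where $SS'\ge\frac\kappa4I$ fails. In the latter case $\bar\sigma^n\bar\sigma^{n\prime}\ge\frac\kappa4I$ and $\chi(S)\le C|S-\bar\sigma|$. This proves (i) and (ii).

For (iii), let $E_t$ be the conditional expectation for the filtration generated by all the noises. Put $\Delta_n=(E_tZ_n)^{1/2}$. For any $U_n$-valued control adapted to this filtration, the trajectories of the two problems from $(t,x)$ satisfy
\[
E_t\sup_s|X^n_s-X_s|^2\le CE_t\int_t^T\min\{1,\delta_n(s)\langle X_s\rangle^2\}\,ds\le C\langle x\rangle^2\Delta_n .
\]
So their costs differ by at most $C\langle x\rangle^2(\Delta_n+\Delta_n^{\alpha/2})$, uniformly in the control. It remains to consider the true coefficients with $U_n$-valued controls. Fixing the paths of the auxiliary noises turns any such control into an element of $\cU$. Hence, by Fubini's theorem, observing these noises does not lower the value. Finally, every $\theta\in\cU$ is the pointwise limit of its nearest-point projections onto $U_n$. By continuity in $v$, the values with control set $U_n$ therefore decrease to $V(t,x)$, and dominated convergence gives (iii).
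\end{proof}

\end{document}
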